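# Density operators and completeness of charges: the $\mathfrak{sl}_N$ case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the functional equations for the inhomogeneous reduced density operators of the $SU(N)$-invariant Heisenberg chain. Their linearization at infinite temperature describes conserved charges. We prove that every quasi-local charge commuting with the Hamiltonian lies in the closed span of the global $\mathfrak{sl}_N$ generators and the logarithmic derivatives of the fused transfer operators. The known quasi-local charges are therefore complete for every $N\ge2$. By the same method we show that, at any nonzero temperature, the exchange, reduction and fusion equations determine all correlation functions from scalar occupation functions.

## 1. Introduction

This paper concerns the integrable chain with Hamiltonian
$$
H=\sum_{x\in\mathbb Z}P_{x,x+1},
$$
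where $P$ permutes two copies of $\mathbb C^N$. For $N=2$ it is the Heisenberg chain. We use functional equations for reduced density operators to answer two questions. What are all the quasi-local conserved quantities? Which data fix the correlation functions at nonzero temperature?

Functional equations for density operators go back to [JMMN]. For $\mathfrak{sl}_2$ the structure of thermal correlators was found by Jimbo, Miwa and Smirnov [JMS]. Aufgebauer and Klümper [AK] showed that a discrete reduced quantum Knizhnik–Zamolodchikov (qKZ) equation characterizes the density operator in that case. Klümper, Nirov and Razumov [KNR] derived the equation for an arbitrary quantum loop algebra, using lines that carry different representations. Their closed equation refers to zero temperature, and they left nonzero temperature as a problem. Related higher-rank work includes [BHN, JB].

Conserved quantities are a closely related subject, since they generate the stationary states. Ilievski, Medenjak and Prosen [IMP] found that the fused transfer operators of the Heisenberg chain produce quasi-local charges independent of the local ones. For higher rank see [FP]. That no further charges are needed is the hypothesis behind the complete generalized Gibbs ensemble [I+]. It is supported by quench calculations and by the string–charge duality [IQDB]. As far as we know, proofs of completeness for interacting chains have been confined to strictly local charges, as in [F].

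We prove two theorems.

* **Theorem 4.2.** Suppose that a translation-invariant operator commutes with $H$ and that its terms of range $r$ decay faster than any power of $r$ in the normalized Hilbert–Schmidt norm. Then it is a limit of linear combinations of the global $\mathfrak{sl}_N$ generators and the charges of the fused transfer operators.
* **Theorem 5.1.** The Gibbs state at any nonzero temperature extends to a positive solution of the exchange, reduction and fusion equations. Every positive solution with the same occupation functions gives the same correlation functions. This also holds for the Gibbs state of any exponentially decaying $SU(N)$-invariant conserved interaction.

Both statements are about the infinite chain, and neither proof uses Bethe vectors or the string hypothesis.

The main tool is a pair of lines with complex conjugate spectral parameters $z,\bar z$. It is a unitary module in a strip, and at the edge of the strip it splits into two summands. The squared norm of a charge and the entropy of a state, both counted per line, are harmonic in $z$. Their boundary values give a closed linear system governed by a killed random walk.

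Section 2 introduces the modules and an algebra containing the observables of all of them. Section 3 shows that a conserved charge solves the linearized functional equations. Completeness is proved in section 4, and the nonlinear equations are treated in section 5. The appendix contains the harmonicity argument used there.

## 2. Yangian modules and integrability objects

### 2.1. Modules and $R$-operators

We write $\langle O\rangle$ for the normalized trace, $\operatorname{tr}_X$ for the normalized partial trace and $\operatorname{Tr}$ for the ordinary trace. Further, $\|O\|_2^2=\langle O^*O\rangle$, $\|O\|$ is the operator norm, and $\operatorname{End}_0$ denotes traceless operators. Put $V=\mathbb C^N$ and $V^n=V^{\otimes n}$.

A module $X$ over the Yangian of $\mathfrak{gl}_N$ is given by its $L$-operator $R_X(w)\in\operatorname{End}(V\otimes X)$. We regard modules as isomorphic if their $L$-operators are conjugate up to a scalar function. Tensor products and shifts are defined by
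$$
R_{X\otimes Y}(w)=R_Y(w)R_X(w),\qquad R_{X(t)}(w)=R_X(w-t).
$$

For $1\le a<N$ and $m\ge1$, let $W^a_m$ be the unitary irreducible $\mathfrak{gl}_N$-module whose diagram is a rectangle with $a$ rows and $m$ columns. The operator $\Omega=\sum E_{ij}\otimes E_{ji}$ has eigenvalues $m$ and $-a$ on $V\otimes W^a_m$. Let $\Sigma$ equal $1$ and $-1$ on the respective eigenspaces. The Kirillov–Reshetikhin module $W^a_m(z)$ is defined by
$$
R_{W^a_m(z)}(w)=\frac{w-z+ic\,\Sigma}{w-z+ic},\qquad c=\frac{m+a}2. \tag{2.1}
$$
Thus $V=W^1_1(0)$. We set $W^a_0=W^0_m=W^N_m=\mathbb C$.

We use three known facts.

**(F1)** A tensor product of modules $W^{a_j}_{m_j}(z_j)$ with all $|\operatorname{Im}z_j|<1/2$ is irreducible. Its isomorphism class is determined by the product of the Drinfeld polynomials of the factors [NT, M].

**(F2)** Each $W^a_m(z)$ is a subquotient of a tensor product of shifted vector modules. For generic parameters, the $R$-operators of that product induce those of the subquotient, up to a scalar. This is the fusion procedure [M].

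**(F3)** The module $W^a_m(k+i/2)\otimes W^a_m(k-i/2)$ has exactly two composition factors,
$$
A=W^a_{m-1}(k)\otimes W^a_{m+1}(k),\qquad B=W^{a-1}_m(k)\otimes W^{a+1}_m(k). \tag{2.2}
$$
This is the $T$-system [KNS, H]. For the passage between quantum loop algebras and Yangians see [GT]. The modules $A$ and $B$ are not isomorphic, and $A$ has the highest weight of the product.

For products as in (F1), there is a unique isomorphism $\check R_{X,Y}:X\otimes Y\to Y\otimes X$ preserving the product of the highest vectors. It is rational in the parameters and regular in the region of (F1). Uniqueness gives the Yang–Baxter equation and the initial condition $\check R_{X,X}=1$. Up to the flip of the factors, $\check R_{V(w),X}$ is $R_X(w)$. In particular,
$$
\check R_{V(t),V}=\frac{1-itP}{1-it}. \tag{2.3}
$$

### 2.2. Unitary modules

A module with an inner product is called *unitary* if $R_X(w)$ is unitary for real $w$. Tensor products of unitary modules are unitary. By Schur's lemma, the inner product on an irreducible unitary module is unique up to a factor. We fix it by giving the highest vector norm one.

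Write $W=W^a_m$. For real $w$, equation (2.1) gives $R_{W(z)}(w)^*=R_{W(\bar z)}(w)^{-1}$. Hence $W(u)$ is unitary for real $u$. Now consider
$$
M(z)=M^a_m(z)=W(z)\otimes W(\bar z),\qquad |\operatorname{Im}z|<1/2 .
$$
The operator $\Gamma=\check R_{W(z),W(\bar z)}$ on $W\otimes W$ satisfies $R_{M(z)}^*\Gamma R_{M(z)}=\Gamma$. Its adjoint is a normalized intertwiner between the same modules, so $\Gamma^*=\Gamma$. It is invertible throughout the strip and equals $1$ for real $z$, so it is positive. The form $(\,\cdot\,,\Gamma\,\cdot\,)$ therefore makes $M(z)$ unitary. Note that $M(\bar z)\cong M(z)$.

We call a module *admissible* if it is a finite tensor product of modules $W^a_m(u)$, $u\in\mathbb R$, and $M^a_m(z)$. Admissible modules are irreducible and unitary, and normalized isomorphisms between them are unitary.

### 2.3. The edge of the strip

**Lemma 2.1.** *Let $z_j=k+iy_j$ with $y_j\uparrow1/2$. After passing to a subsequence, there are unitary identifications of the spaces $M(z_j)$ with $A\oplus B$ under which*
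$$
R_{M(z_j)}(w)\to R_A(w)\oplus\chi(w)R_B(w)
$$
*locally uniformly near the real axis, where $\chi$ is a scalar function. Moreover, $\|\partial_wR_{M(z)}(0)\|$ is bounded on the whole strip.*

*Proof.* Put $x=w-\operatorname{Re}z$ and $y=\operatorname{Im}z$. In an orthonormal basis,
$$
R_{M(z)}(w)=\frac{x^2+K_1x+K_0}{(x+ic-iy)(x+ic+iy)} .
$$
Unitarity at $x=0$ and $x=1$ bounds the matrices $K_0$ and $K_1$. Since $c-|y|\ge1/2$, this proves the last assertion and gives a convergent subsequence.

The limit is a unitary module. It is completely reducible, because $R^*=R^{-1}$ is a polynomial in $R$, so the entries of $R$ generate a $*$-algebra. Traces of products of the entries do not depend on the basis. The limit therefore has the same composition factors as the module in (F3). ∎

We call such a sequence, together with the identifications, a *degenerating sequence at $k$*. We put
$$
p=p^a_m=\dim B/\dim M\in(0,1).
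$$

### 2.4. The algebra of observables

If $Z\cong X\otimes Y$ with all three modules admissible, embed $\operatorname{End}X$ in $\operatorname{End}Z$ by $O\mapsto O\otimes1$. By (F1) and Schur's lemma the embedding is independent of all choices. Let $\mathcal A$ be the inductive limit of these matrix algebras, and let $L^2$ be its completion in $\|\cdot\|_2$.

Let $E_X$ be the orthogonal projection onto $\operatorname{End}X$, and put $E_n=E_{V^n}$. Explicitly,
$$
E_YO=\operatorname{tr}_X\big(\check R_{X,Y}(O\otimes1)\check R_{X,Y}^{-1}\big),\qquad O\in\operatorname{End}X. \tag{2.4}
$$
We call the elements of $\bigcup_n\operatorname{End}V^n$ *local*. They are the local observables of the half-infinite chain with sites $1,2,\dots$.

Adding a line on the left defines an endomorphism $\theta_X(O)=1_X\otimes O$ of $\mathcal A$. We have $\theta_X\theta_Y=\theta_{X\otimes Y}=\theta_Y\theta_X$, and $\theta=\theta_V$ is the lattice shift. Shifting all spectral parameters by a real $t$ defines an automorphism $\sigma_t$.

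The next lemma says that a line passing through a long chain forgets its initial state. This is asymptotic completeness in the sense of Kümmerer and Maassen [KM].

**Lemma 2.2.** *For each admissible $X$ there are $C$ and $\lambda<1$ such that, for all $n,j\ge0$,*
$$
\|(1-E_{n+j})O\|_2\le C\lambda^j\|O\|_2,\qquad O\in\operatorname{End}(V^n\otimes X).
$$
*The constants are locally uniform in the parameters of $X$. For a fixed matrix $O\in\operatorname{End}X$, the terms $O_r=(E_r-E_{r-1})O$ continue holomorphically to a complex neighbourhood of these parameters and decay exponentially, uniformly there.*

*Proof.* The map $1-E_1$ sends $\operatorname{End}_0X$ to $\operatorname{End}V\otimes\operatorname{End}_0X$, and $1-E_j$ is obtained by applying this map $j$ times to the last factor. All assertions follow once some iterate has norm less than one, which is an open condition on complex parameters.

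Let $\mathcal M\subset L^2$ be the closure of the local operators. By finite dimensionality, it suffices to show that no nonzero element of $\operatorname{End}X$ is orthogonal to $\mathcal M$. When this holds, the resulting estimate gives $\operatorname{End}X\subset\mathcal M$.

For $X=V(u)$ and traceless $O$, equation (2.3) gives
$$
E_1O=O/(1+u^2), \tag{2.5}
$$
where on the right $O$ is regarded as a matrix on $V$. This settles the case $X=V(u)$.

If $\operatorname{End}X\subset\mathcal M$, then $\operatorname{End}(X\otimes V^n)=\operatorname{End}(V^n\otimes X)\subset\mathcal M$. If also $\operatorname{End}Y\subset\mathcal M$, approximating its elements by local operators gives $\operatorname{End}(X\otimes Y)\subset\mathcal M$. So $\mathcal M$ contains $\operatorname{End}Y$ for every $Y=V(u_1)\otimes\dots\otimes V(u_n)$ with real $u_j$.

Now let $X$ be arbitrary and let $O\in\operatorname{End}X$ be orthogonal to $\mathcal M$. The right side of (2.4) vanishes for these $Y$, and by rationality also for complex $u_j$. By (F2) it vanishes for $Y=X(t)$ with generic $t$. Letting $t\to0$ and using $\check R_{X,X}=1$, we get $O=0$. ∎

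There is a mirror construction based on the embeddings $O\mapsto1\otimes O$. It describes the left half of the chain. We denote its Hilbert space and projections by $L^2_-$ and $E^-_X$. Lemma 2.2 holds for it with the same proof.

## 3. Conserved charges

### 3.1. Definitions

Let $\mathcal E_r\subset\operatorname{End}V^r$ consist of the operators whose partial traces over the first site and over the last site both vanish. The space $\operatorname{End}_0V^n$ is the orthogonal sum of the translates of the spaces $\mathcal E_r$ that fit into $n$ sites.

A *quasi-local charge*, or simply a *charge*, is a formal sum $Q$ of all translates of operators $q_r\in\mathcal E_r$, $r\ge1$, such that
$$
\|q_r\|_2=O(r^{-l})\quad\text{for every }l .
$$
The inner product of charges is the Hilbert–Schmidt product per site,
$$
(Q,Q')=\sum_r\langle q_r^*q'_r\rangle,\qquad \|Q\|^2=(Q,Q).
$$
The commutator $L=i[H,\cdot\,]$ changes the range by at most one and has norm $O(r)$ on $\mathcal E_r$. It therefore acts on charges, and it is skew-symmetric. We call $Q$ *conserved* if $LQ=0$.

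Let $Q_{V^n}$ be the sum of the terms supported in $[1,n]$. Then $\|Q_{V^r}-Q_{V^{r-1}}\|_2\le\|Q\|$. By Lemma 2.2, the formula
$$
Q(O)=\sum_{r\ge1}\big\langle(Q_{V^r}-Q_{V^{r-1}})\,O_r\big\rangle \tag{3.1}
$$
defines a functional on $\mathcal A$ with $Q(1)=0$ and $Q\circ\theta=Q$.

Each $O\in\mathcal A$ also defines a charge $[O]$, the sum of all translates of $O-\langle O\rangle$. For Hermitian $Q$ we have $(Q,[O])=Q(O)$.

### 3.2. The known charges

The charges $[C]$ with $C\in\operatorname{End}_0V$ are the global $\mathfrak{sl}_N$ generators. To define the others, put
$$
h_{Y,X}=-i\,\check R_{Y,X}^{-1}\,\partial_w\check R_{Y(w),X}\big|_{w=0}\in\operatorname{End}(Y\otimes X),\qquad h_X=h_{V,X}.
$$
These operators are Hermitian and $SU(N)$-invariant. The product rule gives
$$
h_{Y\otimes Y',X}=h_{Y,X}+\theta_Y(h_{Y',X}),\qquad h_{X\otimes X'}=h_X+\theta_X(h_{X'}). \tag{3.2}
$$
We define
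$$
I^a_m(u)=[h_{W^a_m(u)}],\qquad u\in\mathbb R.
$$
By (3.2), $\sum_{j<n}\theta^j(h_X)$ is the logarithmic derivative of the monodromy operator with auxiliary space $X$. So $I^a_m(u)$ is the infinite-chain logarithmic derivative of the fused transfer operator. For $N=2$ these are the charges of [IMP].

**Lemma 3.1.** *The charges $I^a_m(u)$ are conserved.*

*Proof.* Apply (3.2) to both orderings of $V\otimes V(t)$. This gives
$$
\theta_{V(t)}(h_X)-h_X=(\theta-1)h_{V(t),X}.
$$
Hence $Q(\theta_{V(t)}h_X)$ is independent of $t$ for every charge $Q$.

For $O\in\operatorname{End}V^r$, moving $V(t)$ through $r+2$ sites with (2.3) gives
$$
\theta_{V(t)}O=\theta O-tL\theta O+O(t^2r^2\|O\|_2)
$$
in $\operatorname{End}(V^{r+2}\otimes V(t))$. The functional (3.1) has norm $O(r)$ on that space. We may therefore differentiate term by term in the exponentially convergent expansion of $h_X$. The result is that $L[h_X]$ is orthogonal to every charge. ∎

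### 3.3. Linearized density operators

From now on $Q$ is Hermitian. Define $Q_X\in\operatorname{End}_0X$ by $\langle Q_XO\rangle=Q(O)$ for $O\in\operatorname{End}X$. By construction, these operators satisfy the exchange relation and one reduction relation:
$$
Q_{Y\otimes X}=\check R_{X,Y}\,Q_{X\otimes Y}\,\check R_{X,Y}^{-1},\qquad \operatorname{tr}_YQ_{X\otimes Y}=Q_X .
$$
By Lemma 2.2 they are holomorphic near admissible values of the parameters, and
$$
\|Q_{V^n\otimes Z}\|_2\le C_Z\,(n+1). \tag{3.3}
$$

We call $X$ *transparent* if $Q\circ\theta_X=Q$. This is the other reduction relation, $\operatorname{tr}_XQ_{X\otimes Y}=Q_Y$. It suffices to check it on local operators. Indeed, for $O\in\operatorname{End}Y$, Lemma 2.2 and (3.3) give $Q(\theta_X(1-E_n)O)\to0$.

The module $V$ is transparent. If $X$ is transparent, then $X\otimes Y$ is transparent exactly when $Y$ is.

Let $\partial Q\in L^2_-\otimes L^2$ be the sum of the terms of $Q$ that straddle the bond $(0,1)$. This series converges absolutely. Put
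$$
b_{X,Y}=(E^-_X\otimes E_Y)\,\partial Q,\qquad b_{X,\infty}=(E^-_X\otimes1)\,\partial Q .
$$
Both partial traces of $b_{X,Y}$ vanish.

**Lemma 3.2.** *If $X$ is transparent, then for every admissible $Y$*
$$
Q_{X\otimes Y}=Q_X\otimes1+1\otimes Q_Y+b_{X,Y}. \tag{3.4}
$$

*Proof.* The two sides have the same partial traces. It remains to test them on $O\otimes O'$ with $O$ and $O'$ traceless.

Add $n$ copies of $V$ on each side, and move $X$ to the far left and $Y$ to the far right. By Lemma 2.2 and its mirror image, the test operator becomes
$$
1_X\otimes E^-_nO\otimes E_nO'\otimes1_Y
$$
up to an exponentially small error. By (3.3) and transparency,
$$
Q(O\otimes O')=\lim_nQ(E^-_nO\otimes E_nO')=\langle\partial Q\,(O\otimes O')\rangle .\qquad∎
$$

The constants in Lemma 2.2 deteriorate at the edge of the strip, so we need a bound that does not involve them.

**Lemma 3.3.** *We have $\|Q_X\|\le C(\dim X)^2$, where $C$ depends only on $Q$.*

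*Proof.* Let $g>0$ be the distance between two consecutive distinct eigenvalues of $Q_X$. Let $\Pi$ be the spectral projection onto the eigenvalues above this gap. In $\operatorname{End}(V\otimes X)$ put
$$
\Delta=\theta\Pi-\Pi,\qquad \eta=\|\Delta\| .
$$
If $\eta=0$, then $E_n\Pi=E_n\theta^n\Pi$ is a scalar for all $n$, contrary to Lemma 2.2. So $\eta>0$.

Since $Q(\Delta)=0$, Lemma 3.2 gives
$$
\langle\Delta\,\theta Q_X\rangle=-\langle\Delta F\rangle,\qquad F=Q_V\otimes1+b_{V,X}. \tag{3.5}
$$
With respect to the projection $\theta\Pi$, the diagonal blocks of $\Delta$ are those of $\Delta^2$ and $-\Delta^2$. As $\langle\Delta\rangle=0$, we may subtract the midpoint of the gap from $Q_X$. The left side of (3.5) is then at least
$$
\frac g2\|\Delta\|_2^2\ge\frac{g\,\eta^2}{2N\dim X}.
$$
The right side is at most $\eta^2\|F\|_2+\eta\,\|[\theta\Pi,F]\|_2$.

For $O\in\operatorname{End}V^r$ we have
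$$
[\Pi,E_XO]=E_X[\Pi-\theta^r\Pi,O],\qquad\|\Pi-\theta^r\Pi\|\le r\eta .
$$
Hence $\|[\theta\Pi,F]\|_2\le2\eta\sum_rr^2\|q_r\|_2$, and the right side of (3.5) is $O(\eta^2)$.

Dividing by $\eta^2$ gives $g\le C\dim X$. Since $Q_X$ is traceless and has fewer than $\dim X$ gaps, the lemma follows. ∎

### 3.4. The second reduction relation

**Proposition 3.4.** *If $Q$ is conserved, every admissible module is transparent. Along a degenerating sequence, every limit point of $Q_{M(z_j)}$ has the form*
$$
(Q_A-pf)\oplus\big(Q_B+(1-p)f\big),\qquad f\in\mathbb R. \tag{3.6}
$$

*Proof.* **Step 1: the boost preserves conserved charges.** Consider the boost derivation [T] of the local algebra,
$$
\delta=-i\Big[\sum_{x\ge1}xP_{x,x+1},\,\cdot\,\Big].
$$
It satisfies $\delta\theta-\theta\delta=-L\theta$. Since $Q$ is conserved, the functional $Q'=Q\circ\delta$ is shift invariant.

The map $\delta$ sends $\mathcal E_r$ into translates of $\mathcal E_{r-1}$, $\mathcal E_r$ and $\mathcal E_{r+1}$, with norm $O(r^2)$. So $Q'$ is the functional of a charge.

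Away from the end of the chain, $L_3=[\delta,L]$ is the commutator with a multiple of $\sum_x[P_{x,x+1},P_{x+1,x+2}]$. This is the next local integral of motion, so $L_3$ commutes with $L$. From $Q\circ L=0$ we get $Q'\circ L=Q\circ L_3$, that is, $LQ'=L_3Q$. Therefore
$$
\|LQ'\|^2=(LQ',L_3Q)=-(Q',L_3LQ)=0 .
$$
By induction, every $Q\circ\delta^j$ is a conserved charge, and in particular is shift invariant.

**Step 2: $V(t)$ is transparent.** Let $O\in\operatorname{End}V^n$. For $x\le n$, the operator $\check R_{V(t)^{\otimes n},V^{n+1}}$ contains exactly $x$ factors (2.3) on the bond $(x,x+1)$. Thus $\sigma_tO=O+t\,\delta O+O(t^2)$ in $\operatorname{End}(V^{n+1}\otimes V(t)^{\otimes n})$.

The function $\phi(t',t)=Q(\sigma_{t'}\theta\sigma_tO)$ is real analytic on $\mathbb R^2$. By the preceding expansion and Step 1,
$$
\partial_{t'}^j\partial_t^l\phi(0,0)=Q(\delta^j\theta\delta^lO)=Q(\delta^{j+l}O).
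$$
So $\phi$ depends only on $t'+t$. Consequently $Q(\theta_{V(t)}O)=\phi(t,-t)=Q(O)$.

**Step 3: passage to pairs.** Suppose that $W(u)=W^a_m(u)$ is transparent for all real $u$. For local $O$, the function $Q(1_{W(z_1)\otimes W(z_2)}\otimes O)$ is holomorphic near admissible points and equals $Q(O)$ for real $z_1,z_2$.

Its restriction to $(z_1,z_2)=(z,\bar z)$ is real analytic on the strip and constant near the real axis. It is therefore constant, and every $M(z)$ is transparent.

**Step 4: passage to the edge.** Take a degenerating sequence, and write $M=M(z_j)$. Applying Lemma 2.1 to each term of $\partial Q$ gives
$$
b_{M,Y}\to b_{A,Y}\oplus b_{B,Y},\qquad b_{Y,M}\to b_{Y,A}\oplus b_{Y,B}. \tag{3.7}
$$
The first limit also holds for $Y=\infty$.

By Lemma 3.3 the sequence $Q_M$ has limit points. Let $F$ be one of them. For transparent $Y$, the exchange relation and (3.4) give
$$
\check R_{Y,M}\,(Q_Y+Q_M+b_{Y,M})=(Q_M+Q_Y+b_{M,Y})\,\check R_{Y,M}. \tag{3.8}
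$$

Take $Y=V(w)$ and pass to the limit. The off-diagonal blocks of $F$ intertwine $R_A(w)$ and $\chi(w)R_B(w)$ for all real $w$. They vanish because $A\not\cong B$.

Next take $Y=V^n$. Let $F_A$ be the diagonal block of $F$ on $A$, and put $C=F_A-Q_A$. By (3.4) for $Y\otimes A$, the corresponding block of the limit of (3.8) is the following identity in $\mathcal A$:
$$
Q_{Y\otimes A}+\theta^nC=C+Q_A+\theta_AQ_Y+b_{A,Y}. \tag{3.9}
$$
Applying $E_A$ gives $C=E_A\theta^nC$. The operator $\theta^nC-\langle C\rangle$ is orthogonal to $\operatorname{End}V^n$, so $E_A\theta^nC\to\langle C\rangle$ by Lemma 2.2. Thus $C$ is a scalar, and it cancels from (3.9).

Reading (3.9) on $A\otimes Y$ and tracing over $A$ now gives $\operatorname{tr}_AQ_{A\otimes Y}=Q_Y$. Hence $A$ is transparent. The same argument applies to $B$. Since $F$ is traceless, it has the form (3.6).

**Step 5: induction.** Start from $W^1_1$. The transparency of $A$ gives that of all $W^1_m$ by induction on $m$. The transparency of $B$ then gives that of all $W^a_m$ by induction on $a$. Step 3 covers the pairs. ∎

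### 3.5. Reduction to invariant charges

**Lemma 3.5.** *If $Q$ is conserved, then $Q-[C]$ is $SU(N)$-invariant for some Hermitian $C\in\operatorname{End}_0V$.*

*Proof.* By (2.5) and the iteration in Lemma 2.2, $\|O_r\|_2\le\|O\|_2/(1+u^2)$ for $O\in\operatorname{End}_0V(u)$. Hence $b_{V(u),Y}$ and $b_{Y,V(u)}$ are $O(u^{-2})$.

For $Y=V^n$ we have
$$
R_Y(u)=1+\frac iu(\Omega_Y-n)+O(u^{-2}),\qquad \Omega_Y=\sum_{x=1}^nP_{0,x}.
$$
Let $C$ be a limit point of $Q_{V(u)}$ as $u\to\infty$. It exists by Lemma 3.3. The exchange relation for $V(u)\otimes Y$ gives, at order $1/u$,
$$
[\Omega_Y,\;C\otimes1+1\otimes Q_Y]=0 .
$$
Since $\Omega_Y$ commutes with $\sum_{x=0}^nC_x$, it commutes with $1\otimes(Q_Y-\sum_{x=1}^nC_x)$. This is the required invariance, for every $n$. ∎

## 4. Completeness

### 4.1. A linear system

Put $s(u)=1/(2\cosh\pi u)$, so that $\int s=1/2$. Given measurable functions $n^a_m:\mathbb R\to[0,1]$, define an operator on families of functions by
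$$
(\mathcal K_ng)^a_m=s*\Big[(1-n^a_m)(g^a_{m-1}+g^a_{m+1})+n^a_m(g^{a-1}_m+g^{a+1}_m)\Big].
$$
Here $g^a_0=g^0_m=g^N_m=0$.

This operator arises as follows. Let $g$ be a real function on isomorphism classes of admissible modules that is additive under tensor products. Suppose that $g(M^a_m(z))$ is bounded and harmonic on the strip. Suppose also that its boundary value at $k+i/2$ is, for almost every $k$,
$$
(1-n^a_m(k))\,g(A)+n^a_m(k)\,g(B)+\phi^a_m(k). \tag{4.1}
$$
The function $g(M(z))$ is even in $\operatorname{Im}z$, and on the real axis it equals $2g^a_m(u)$, where $g^a_m(u)=g(W^a_m(u))$. The Poisson formula for the strip therefore gives
$$
g=\mathcal K_ng+s*\phi. \tag{4.2}
$$

Let $G$ be the minimal nonnegative solution of
$$
G^a_m=\delta_{a1}\delta_{m1}\,s+s*\sum_{\pm}\Big[(1-n^a_{m\pm1})G^a_{m\pm1}+n^{a\pm1}_mG^{a\pm1}_m\Big], \tag{4.3}
$$
with the same boundary convention. These are the usual Bethe equations for the total densities of states. Here they appear as the equations for a Green function.

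**Lemma 4.1.** *Equation (4.2) has at most one solution consisting of bounded functions with $\sup_{a,u}|g^a_m(u)|=o(m)$. If $\phi\ge0$, such a solution satisfies*
$$
g^1_1(0)=\sum_{a,m}\int G^a_m\phi^a_m\,dk .
$$

*Proof.* The operator $\mathcal K_n$ is the transition operator of the following walk. From $(a,m,u)$, first move $u$ to $k$ with density $2s(u-k)$. Then change $m$ by $\pm1$ with probability $1-n^a_m(k)$, and otherwise change $a$ by $\pm1$. Both signs are equally likely. The walk is killed when $m=0$ or $a\in\{0,N\}$.

The stopped coordinates $m$ and $a$ are nonnegative martingales, so they converge almost surely. One of them changes by one at each step. Hence the walk is killed almost surely.

If $|g^a_m|\le\varepsilon m+C_\varepsilon$, then
$$
|\mathcal K_n^jg|\le\varepsilon m+C_\varepsilon\Pr(\text{alive after }j\text{ steps}).
$$
So $\mathcal K_n^jg\to0$ pointwise. Iterating (4.2) proves both assertions, because $G$ is the sum of the corresponding series of kernels. ∎

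### 4.2. Two additive functions

Let $Q$ be Hermitian, conserved and $SU(N)$-invariant. Define
$$
\nu(X)=\|Q_X\|_2^2+\|b_{X,\infty}\|_2^2,\qquad e(X)=Q(h_X).
$$
Then $\nu(V)=\|Q\|^2$ and $e(W^a_m(u))=(Q,I^a_m(u))$.

The function $e$ is additive by (3.2) and Proposition 3.4. The three terms in (3.4) are orthogonal, so
$$
\nu(X)=\lim_Y\big(\|Q_{X\otimes Y}\|_2^2-\|Q_Y\|_2^2\big).
$$
Here and below $\lim_Y$ is taken over admissible modules, directed by $Y\prec Y\otimes Y'$. Telescoping shows that $\nu$ is additive too.

Both functions continue holomorphically near admissible parameters. For $\nu$, write it as $\langle Q_X^2\rangle+\langle b_{X,\infty}^2\rangle$ and use that the inclusion $\operatorname{End}X\to L^2_-$ is holomorphic by Lemma 2.2.

Near the real axis, additivity then gives $\nu(M(z))=\nu(W(z))+\nu(W(\bar z))$, which is harmonic. By real analyticity, $\nu(M(z))$ is harmonic on the whole strip. The same holds for $e(M(z))$. Both functions are bounded there by Lemmas 2.1 and 3.3, so they have vertical boundary limits almost everywhere.

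We compute these limits along a degenerating sequence for which (3.6) holds. By (3.7),
$$
\nu(M)\to(1-p)\nu(A)+p\,\nu(B)+p(1-p)f^2. \tag{4.4}
$$
By Lemma 2.1, $h_M$ tends to $h_A\oplus(h_B+\text{const})$. Using $e(M)=\langle Q_{V\otimes M}h_M\rangle$, we obtain
$$
e(M)\to(1-p)e(A)+p\,e(B)+(1-p)\gamma f,\qquad \gamma=\lim\langle h_M\rangle-\langle h_A\rangle. \tag{4.5}
$$

The trace $\langle h_X\rangle$ is additive. From (2.1) and $\langle\Omega\rangle=am/N$ we find
$$
\langle h_{W^a_m(z)}\rangle=\frac{m(1-a/N)}{z^2+c^2}.
$$
Substitution gives
$$
\gamma^a_m(k)=\frac{a(N-a)}{N\,\big(k^2+(c-\frac12)^2\big)\big(k^2+(c+\frac12)^2\big)}>0 .
$$
So, for almost every $k$, equation (4.5) determines $f=f^a_m(k)$ independently of the degenerating sequence. The function $f^a_m$ is bounded and measurable, and it depends linearly on $Q$.

As a check, take $N=2$ and $Q=H$. Then
$$
\nu(W^1_m(u))=-e(W^1_m(u))=\frac{m(m+2)}{4(u^2+c^2)^2},
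$$
and both (4.4) and (4.5) hold at $m=1$, $k=0$ with $f=-32/9$.

### 4.3. The completeness theorem

**Theorem 4.2.** *Let $N\ge2$. In the Hilbert completion of the space of charges, the closure of the conserved quasi-local charges is*
$$
\overline{\operatorname{span}}\,\big\{\,[C],\ I^a_m(u)\ :\ C\in\mathfrak{sl}_N,\ 1\le a<N,\ m\ge1,\ u\in\mathbb R\,\big\}.
$$
*For every Hermitian $SU(N)$-invariant conserved charge,*
$$
\|Q\|^2=\sum_{a,m}p^a_m(1-p^a_m)\int G^a_m(k)\,f^a_m(k)^2\,dk, \tag{4.6}
$$
*where $G$ is defined by (4.3) with $n=p$.*

*Proof.* The listed charges are conserved. For the converse we may take Hermitian and anti-Hermitian parts and apply Lemma 3.5. So let $Q$ be Hermitian, conserved and invariant.

Equations (4.4) and (4.5) give
$$
\nu=\mathcal K_p\nu+s*\big(p(1-p)f^2\big), \tag{4.7}
$$
$$
e=\mathcal K_pe+s*\big((1-p)\gamma f\big). \tag{4.8}
$$
The operator $Q_{W^a_m(u)}$ is traceless and commutes with $SU(N)$, so it vanishes by Schur's lemma. Hence $0\le\nu^a_m(u)\le\|\partial Q\|_2^2$. Lemma 4.1 applied to (4.7) proves (4.6).

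We next show that, for fixed $a$ and $m$, the maps $Q\mapsto f^a_m$ and $Q\mapsto e^a_m$ are continuous into $L^2(s\,dk)$. The walk reaches $(a,m)$ from $(1,1)$ with positive probability in some number $j\ge1$ of steps. Each convolution power of $s$ is bounded below by a positive multiple of $s$. Together with $\nu\ge\mathcal K_p^j\nu$, this gives
$$
G^a_m\ge c_{a,m}\,s,\qquad \int\nu^a_m\,s\,dk\le C_{a,m}\|Q\|^2,
$$
with $c_{a,m}>0$. The first inequality and (4.6) give the continuity of $f^a_m$. The second gives that of $e^a_m$, because $\|h_{W(u)}\|\le2$ implies
$$
|e^a_m(u)|^2\le4\|Q_{V\otimes W(u)}\|_2^2\le4\big(\|Q\|^2+\nu^a_m(u)\big).
$$

Let $Q^\perp$ be the component of $Q$ orthogonal to all $I^a_m(u)$. It need not be quasi-local a priori, so we approximate it. Choose $Q^{(j)}\to Q^\perp$ such that each $Q-Q^{(j)}$ is a finite real combination of the $I^a_m(u)$. Each $Q^{(j)}$ is a Hermitian invariant conserved charge.

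By (4.6), the families $f^{(j)}$ converge in the weighted $L^2$ space of that formula. Their limit $f^\perp$ has norm $\|Q^\perp\|$.

Each component of $e^{(j)}$ is a Cauchy sequence in $L^2(s\,dk)$ and tends to zero pointwise. So it tends to zero in $L^2(s\,dk)$. Passing to the limit in (4.8) gives
$$
s*(\gamma f^\perp)=0
$$
for every $a$ and $m$.

Consider the Poisson integral with boundary values $\gamma f^\perp$ on both edges of the strip. It vanishes on the real axis, and by evenness so does its normal derivative. It therefore vanishes identically, and $\gamma f^\perp=0$. Since $\gamma>0$, we conclude that $f^\perp=0$ and $Q^\perp=0$. ∎

## 5. Density operator at nonzero temperature

### 5.1. The functional equations

We now consider positive operators $D_X$ of trace one, defined for all admissible $X$. The exchange equation is
$$
D_{X'}=\varphi\,D_X\,\varphi^{-1}\quad\text{for every isomorphism }\varphi:X\to X'. \tag{5.1}
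$$
The reduction equations are
$$
\operatorname{Tr}_YD_{X\otimes Y}=\operatorname{Tr}_YD_{Y\otimes X}=D_X . \tag{5.2}
$$

The fusion equation involves measurable *occupation functions* $n^a_m:\mathbb R\to[0,1]$. It requires that, for all $a,m$ and almost every $k$, along some degenerating sequence at $k$,
$$
D_{M(z_j)\otimes Y}\to\big(1-n^a_m(k)\big)D_{A\otimes Y}\ \oplus\ n^a_m(k)\,D_{B\otimes Y} \tag{5.3}
$$
in trace norm, uniformly in $Y$.

For $N=2$, $m=1$ and $n=1$, equation (5.3) says that two lines at the crossing distance collapse to a singlet. This is the mechanism behind the reduced qKZ equation. In general both fusion channels contribute.

By (5.2), the operators $D_{V^l}$ define a translation-invariant state of the chain. We call it the *homogeneous state* of the solution.

**Theorem 5.1.** *Let $Q$ be a Hermitian $SU(N)$-invariant conserved charge such that $\|q_r\|$ decays exponentially. An example is $Q=\beta H$ with any real $\beta$. Let $\omega_Q$ be its Gibbs state.*

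1. *For suitable occupation functions $n$, equations (5.1)–(5.3) have a solution whose homogeneous state is $\omega_Q$.*
2. *Every solution with these occupation functions has homogeneous state $\omega_Q$.*

*Moreover, the homogeneous state of any solution of (5.1)–(5.3) has mean entropy*
$$
\sum_{a,m}\int G^a_m(k)\,\mathsf h\big(n^a_m(k)\big)\,dk,\qquad \mathsf h(x)=-x\log x-(1-x)\log(1-x), \tag{5.4}
$$
*where $G$ is defined by (4.3).*

Expression (5.4) is the Yang–Yang entropy [YY]. The proof occupies the next two subsections.

We use the following standard facts about chains with exponentially decaying interactions [A, BR]. The KMS state is unique. It is characterized by the energy–entropy inequalities for local operators. In the translation-invariant case it is the unique invariant state maximizing mean entropy minus mean energy.

### 5.2. Existence

The series for $\partial Q$ now converges exponentially in operator norm, and the maps $E_X^-\otimes E_Y$ contract that norm. By (3.4), the operators $Q_{V^l\otimes X\otimes V^l}$ define, as $l\to\infty$, an exponentially decaying interaction on the chain with one impurity site $X$. Let $D_X$ be the restriction of its KMS state to the impurity.

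Equation (5.1) is immediate, and the homogeneous state is $\omega_Q$.

To prove (5.2), consider the Gibbs density operators $e^{-Q_Z}/\operatorname{Tr}e^{-Q_Z}$ for
$$
Z=Y'_l\otimes V^l\otimes X\otimes V^l\otimes Y_l,
$$
with arbitrary admissible $Y_l$ and $Y'_l$. By (3.4), the commutator of $Q_Z$ with a fixed local operator near $X$ converges in norm, and the limit is independent of $Y_l$ and $Y'_l$. The energy–entropy inequalities pass to the limit. So the restrictions of these Gibbs states to $X$ converge to $D_X$.

Moving $Y$ outwards through $V^l$ does not change the restriction to $X$. This gives both equations (5.2).

Now fix $k$ at which $f=f^a_m(k)$ is defined, and take any degenerating sequence. Lemma 2.1, applied to each term of $\partial Q$, together with (3.4) and (3.6), gives
$$
Q_{V^l\otimes M(z_j)\otimes Y\otimes V^l}-\Big[\big(Q_{V^l\otimes A\otimes Y\otimes V^l}-pf\big)\oplus\big(Q_{V^l\otimes B\otimes Y\otimes V^l}+(1-p)f\big)\Big]\to0
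$$
in operator norm. The convergence is uniform in $l$ and $Y$, because only the factors $R_{M(z_j)}(0)$ and the term $Q_{M(z_j)}$ vary.

The trace distance between two Gibbs density operators is at most the norm distance between their Hamiltonians. This follows from Pinsker's inequality applied to the sum of the two relative entropies.

The Gibbs operator of the bracketed Hamiltonian is the direct sum of the Gibbs operators with impurities $A\otimes Y$ and $B\otimes Y$, with weights $1-n_{l,Y}$ and $n_{l,Y}$. All limit points of $n_{l,Y}$ as $l\to\infty$ lie within $\varepsilon_j$ of $\operatorname{Tr}(D_{M(z_j)}1_B)$, where $\varepsilon_j\to0$ does not depend on $Y$.

Hence $n^a_m(k)=\lim_ln_{l,Y}$ exists, is independent of $Y$ and is measurable in $k$. Letting $l\to\infty$ gives (5.3). This proves part 1.

### 5.3. Uniqueness

Let $D$ be any solution of (5.1)–(5.3), and let $S$ denote the von Neumann entropy. Define the entropy and the energy of a line by
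$$
\mathsf S(X)=\lim_Y\big[S(D_{X\otimes Y})-S(D_Y)\big],
$$
$$
\mathsf E(X)=\lim_Y\big[\operatorname{Tr}D_{X\otimes Y}Q_{X\otimes Y}-\operatorname{Tr}D_YQ_Y\big].
$$
The first bracket decreases with $Y$ by strong subadditivity [LR], and its modulus is at most $\log\dim X$. The second equals $\operatorname{Tr}D_{X\otimes Y}(Q_X+b_{X,Y})$, which converges because $\partial Q$ converges in norm. Both functions are additive by telescoping.

The number $\mathsf E(V)$ is the mean energy of the homogeneous state.

The number $\mathsf S(V)$ is its mean entropy. Taking $Y=V^l$ gives one inequality. For the other, monotonicity and the chain rule give
$$
S(D_{V\otimes Y})-S(D_Y)\ge\frac1l\big[S(D_{V^l\otimes Y})-S(D_Y)\big]\ge\frac1l\big[S(D_{V^l})-2\log\dim Y\big],
$$
and we let $l\to\infty$.

The functions $\mathsf S(M(z))$ and $\mathsf E(M(z))$ are bounded on the strip, the latter by Lemma 3.3. We show in the appendix that they are harmonic.

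By the Alicki–Fannes inequality [AF], a change of size $\varepsilon$ in trace norm changes a conditional entropy by $O(\varepsilon\log(1/\varepsilon))$. The constant does not depend on the conditioning system. Equations (5.3), (3.6) and (3.7) therefore show that $\mathsf S$ and $\mathsf E$ have boundary values of the form (4.1), with
$$
\phi=\mathsf h(n)\qquad\text{and}\qquad\phi=(n-p)f
$$
respectively.

Further,
$$
|\mathsf S^a_m|\le\log\dim W^a_m=o(m),\qquad|\mathsf E^a_m|\le\|\partial Q\|,
$$
where the second bound uses $Q_{W(u)}=0$. So Lemma 4.1 applies to both functions. It gives (5.4), and it shows that $\mathsf S(V)$ and $\mathsf E(V)$ depend on the solution only through $n$.

A solution with the occupation functions of part 1 thus has the same mean entropy and mean energy as $\omega_Q$. By the variational principle its homogeneous state is $\omega_Q$. This completes the proof of Theorem 5.1. ∎

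## 6. Conclusions

The fused transfer operators and the global symmetry account for all quasi-local conserved charges of the $SU(N)$ chain. At any nonzero temperature, the exchange, reduction and fusion equations determine its correlation functions from the occupation functions. In particular, two Gibbs states of the kind considered in Theorem 5.1 coincide whenever their occupation functions do. Both results come from the linear system (4.2), applied in turn to the norm of a charge and to the entropy of a state.

Theorem 4.2 assumes decay faster than any power and does not cover the larger class of pseudolocal charges of [D]. Theorem 5.1 characterizes the correlation functions but gives no closed formula for them. We have also treated only the rational $\mathfrak{sl}_N$ chain. The main obstacle to the general setting of [KNR] is the bound on $\nu^a_m$ for large $m$, which here follows from Schur's lemma.

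## Appendix: Harmonicity of entropy and energy

We first record a continuity estimate. Suppose that
$$
\|\check R_{X,X'}-U\otimes U^{-1}\|\le\varepsilon \tag{A.1}
$$
for a unitary $U:X\to X'$. Apply (5.1) to $X\otimes X'\otimes Y$ and trace over the first factor. This gives
$$
\|D_{X\otimes Y}-U^{-1}D_{X'\otimes Y}U\|_1\le2\varepsilon
$$
for all $Y$.

The same argument applies to $Q_{X\otimes X'\otimes Y}-1\otimes Q_Y$, whose operator norm is bounded independently of $Y$. It shows that $U$ carries $Q_X+b_{X,Y}$ to $Q_{X'}+b_{X',Y}$ up to $O(\varepsilon)$. With the Alicki–Fannes inequality we get, for $g=\mathsf S$ or $g=\mathsf E$ and fixed dimension,
$$
|g(X)-g(X')|=O\big(\varepsilon\log(1/\varepsilon)\big). \tag{A.2}
$$
The initial condition $\check R_{X,X}=1$ now shows that $g(M(z))$ is continuous.

Fix $z$ in the strip and put $\omega=e^{2\pi i/3}$. For small $\zeta$ define
$$
X_\zeta=\bigotimes_{j=0}^2M(z+\omega^j\zeta),\qquad Y_\zeta=\bigotimes_{j=0}^2W(z+\omega^j\zeta).
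$$
Let $C_j(\zeta):Y_\zeta\to Y_{\omega^j\zeta}$ be the normalized isomorphisms, viewed as matrices on $W^{\otimes3}$. They are holomorphic and satisfy
$$
C_j(0)=1,\qquad C_l(\omega^j\zeta)C_j(\zeta)=C_{l+j}(\zeta).
$$
The average $J(\zeta)=\frac13\sum_jC_j(\zeta)$ is invertible for small $\zeta$, and $J(\omega\zeta)C_1(\zeta)=J(\zeta)$. Hence, for admissible $Z$, the holomorphic function
$$
(1\otimes J(\zeta))\,\check R_{Y_\zeta,Z}\,(J(\zeta)^{-1}\otimes1)
$$
is invariant under $\zeta\mapsto\omega\zeta$. It therefore equals $\check R_{Y_0,Z}+O(|\zeta|^3)$.

Treat the three conjugate factors of $X_\zeta$ in the same way, and take $Z=X_0$. We obtain a linear isomorphism $\tilde J:X_\zeta\to X_0$ with
$$
\check R_{X_\zeta,X_0}=\tilde J\otimes\tilde J^{-1}+O(|\zeta|^3).
$$
The left side is unitary, so all ratios of singular values of $\tilde J$ are $1+O(|\zeta|^3)$. Replacing $\tilde J$ by the unitary in its polar decomposition gives (A.1) with $\varepsilon=O(|\zeta|^3)$.

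By (A.2) and additivity,
$$
\sum_{j=0}^2g\big(M(z+\omega^j\zeta)\big)-3g(M(z))=O\big(|\zeta|^3\log(1/|\zeta|)\big).
$$
Averaging over the argument of $\zeta$, we see that the mean of $g(M(\cdot))$ over a circle of radius $r$ differs from its value at the centre by $o(r^2)$. A continuous function with this property at every point is harmonic, by the Blaschke–Privalov theorem.
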